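# Energy drift of symplectic integrators on the exponential time scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** A symplectic integrator with step size $h$ nearly conserves an analytic Hamiltonian for $e^{c/h}$ steps. We prove that this time scale is sharp for typical chaotic systems. For almost every analytic Hamiltonian with a horseshoe, and for every sufficiently small $h$, some numerical trajectories change their energy by an amount independent of $h$ within $e^{C/h}$ steps. The result covers collective integrators on products of spheres, all symplectic Runge–Kutta methods, and the Störmer–Verlet method. On $S^2\times S^2$ no horseshoe has to be assumed.

**MSC 2020:** 65P10, 37M15, 37J40

## 1. Introduction

The basic question about a symplectic integrator is: given a Hamiltonian $H$ and a small step size $h$, for how long does a numerical trajectory keep its energy? The known answers are of three kinds.

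1. If $H$ is analytic and the trajectory stays in a compact set, a method of order $p$ has energy error $O(h^p)$ for $e^{c/h}$ steps. This is the main theorem of backward error analysis [2, 12, 13], and it goes back to Neishtadt [20].
2. On numerical KAM tori the error stays small for ever [22]. With one degree of freedom these tori are curves, and they also confine the trajectories between them.
3. Exact conservation is in general impossible [9]. The exponentially small effects neglected by backward error analysis do occur, since separatrices split [8, 10].

The first two results limit the drift, and the third gives only errors that vanish with $h$. None of them decides whether a typical system eventually loses its energy, or when.

McLachlan, Modin and Verdier [18] constructed *collective integrators* on $S^2$ from symplectic Runge–Kutta methods. Their test problem, the rigid body, has one degree of freedom, and they proposed the same construction for systems on $(S^2)^N$. In this paper we show that for $N\ge2$ the energy of a typical chaotic system does drift, on precisely the exponential time scale. The same holds for the standard methods on $\mathbb R^{2N}$. We know of no earlier proof of such a drift for typical Hamiltonians, even without a time bound.

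The drift is a form of Arnold diffusion, and several ingredients come from that subject.

- Energy transport along a horseshoe is Mather's mechanism; see Bolotin and Treschev [3].
- We use the scattering maps of Delshams, de la Llave and Seara [4], and we view discretisation as rapid forcing, following Fiedler and Scheurle [8].
- Moeckel [19] and Le Calvez [16] identified common invariant curves as the obstruction to drift.
- The normal form in §4.4 follows an idea of Dolgopyat and Krikorian [6]. The Diophantine condition in §4.1 resembles that of [5].

The closest result is due to Gelfreich and Turaev [11]. They obtain drift, without a time bound, for generic analytic symplectic maps, and we borrow their idea of comparing invariant curves at two parameter values. Their theorem does not apply here, because a generic map is not a step of an integrator. In our problem one Hamiltonian must serve all step sizes, and an exponentially small effect must be bounded from below.

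Section 2 states the result, and Section 3 collects the tools. The proof occupies Section 4, and Section 5 lists what remains open. Two appendices contain a variation formula and the case $S^2\times S^2$.

## 2. Main result

We treat three settings together. In each, $M$ is an open subset of a phase space of dimension $2N\ge4$, and $\Phi_h(H)$ is one step of the integrator. The map $\xi\colon M\to\mathbb R^d$ lists the variables in which $H$ may be perturbed.

- **(S)** The phase space is $(S^2)^N$, and $\xi$ is the inclusion into $\mathbb R^{3N}$. The integrator is that of [18]: lift $H$ by $N$ copies of the Hopf map, apply a symplectic Runge–Kutta method, and project. Here $H$ is given near $M$ in $\mathbb R^{3N}$.
- **(R)** The phase space is $\mathbb R^{2N}$, the map $\xi$ is the identity, and $\Phi_h$ is a symplectic Runge–Kutta method.
- **(V)** The Hamiltonian is $\frac12|p|^2+V(q)$ on $\mathbb R^{2N}$, we take $\xi=q$, and $\Phi_h$ is the Störmer–Verlet method.

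All Runge–Kutta methods are assumed consistent.

Fix any real-analytic Hamiltonian $H_0$ of the relevant form, any $\sigma>0$, and $\rho$ with $|\xi|_\infty<\rho$ on $M$. Put
$$H_g=H_0+\sigma\sum_{\alpha\in\mathbb N^d}g_\alpha(\xi/\rho)^\alpha ,$$
where the $g_\alpha$ are independent and uniform on $[-1,1]$. "Almost every" refers to this measure, as in Kaloshin and Hunt [15].

We say that $H$ has a *horseshoe at energy* $E$ if the level $H=E$ contains a hyperbolic periodic orbit with a homoclinic orbit that is transverse within the level. This condition is open. In particular, if $H_0$ has a horseshoe and $\sigma$ is small, then every $H_g$ has one.

**Theorem 2.1.** *In each of the settings (S), (R) and (V), the following holds for almost every $g$. Suppose that $H=H_g$ has a horseshoe at energy $E_*$. Then there are an open interval $I\ni E_*$, a compact set $\Omega\subset M$, and constants $C,h_0>0$ with this property.*

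*For every $h\in(0,h_0]$ and every sequence $E_0,E_1,\ldots$ in $I$, there are a numerical trajectory $x_{n+1}=\Phi_h(H)(x_n)$ in $\Omega$ and integers $0=n_0\le n_1\le\cdots$ such that*
$$|H(x_{n_i})-E_i|\le Ch^2,\qquad n_{i+1}-n_i\le e^{C/h}.$$

So the numerical energy can follow any itinerary in an interval that does not shrink with $h$. No small step size is excluded.

Let $n_\delta(h)$ be the least $n$ for which some numerical trajectory has $|H(x_n)-H(x_0)|\ge\delta$.

**Corollary 2.2.** *Let $M=(S^2)^N$. For almost every $g$ such that $H_g$ has a horseshoe, there are $\delta,c,C>0$ with*
$$e^{c/h}\le n_\delta(h)\le e^{C/h}\qquad\text{for all small }h .$$
*If $N=2$, this holds for almost every $g$.*

The lower bound is the classical one, and the upper bound follows from Theorem 2.1. Appendix B shows that almost every $H_g$ on $S^2\times S^2$ has a horseshoe.

## 3. Preliminaries

Fix $g_*$ and $E_*$ such that $H_*=H_{g_*}$ has a horseshoe at energy $E_*$, with periodic orbit $\gamma$. Let $\mathcal B$ be a neighbourhood of $g_*$ obtained by restricting finitely many coefficients to short closed intervals. Let $J_0\Subset J_1\Subset J$ be short compact intervals around $E_*$.

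It suffices to prove the conclusion of Theorem 2.1 for almost every $g\in\mathcal B$, with $I=\operatorname{int}J_0$. Indeed, the interiors of countably many sets $\mathcal B\times J_0$ cover all such pairs $(g_*,E_*)$. We may therefore shrink $\mathcal B$ and $J$ when needed.

We work on a compact connected domain $\Omega$ whose interior contains the orbits used below. The $H_g$ are uniformly bounded on a fixed complex neighbourhood of $\Omega$. We write $\varphi_H^t$ for the exact flow and $\|\cdot\|_r$ for the $W^{r,\infty}$ norm.

### 3.1. Integrators

The estimates in this subsection hold uniformly on a complex neighbourhood of $\Omega$, and hence in every $C^r$ norm. We need two properties of the integrator, which are checked in Appendix A.

**(P1)** The family $h\mapsto\Phi_h(H)$ is a Hamiltonian isotopy, analytic in $(h,x,H)$, and $\Phi_h(H)=\varphi_H^h+O(h^3)$.

**(P2)** There are real numbers $b_i,c_i$ with $\sum b_i=1$, and stage maps $\Xi_i=\xi\circ\varphi_H^{c_ih}+O(h^2)$ analytic in $(h,x,H)$, such that for every polynomial $v$
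$$\partial_\mu\big|_{\mu=0}\Phi_h(H+\mu\, v\circ\xi)=T\Phi_h(H)\circ X_U,\qquad U=h\sum_i b_i\,v\circ\Xi_i .$$

By (P1), backward error analysis applies ([2], [13, §IX.3, §IX.7]). It gives a formal Hamiltonian $H+\sum_{j\ge2}h^jH_j$, whose terms depend analytically on $H$ and satisfy $|H_j|\le(Cj)^j$.

For $h\in[\frac1{\nu+1},\frac1\nu]$, let $K_\nu(H,h)$ be the truncation at order $\lfloor c_0\nu\rfloor$, with $c_0>0$ small. Then
$$\Phi_h(H)=\varphi^h_{K_\nu}+O(e^{-c\nu}).\tag{1}$$
The coefficient bounds and Cauchy's estimate give, for each fixed polynomial $v$,
$$K_\nu=H+O(h^2),\quad \partial_hK_\nu=O(h),\quad \partial_\mu K_\nu(H+\mu\,v\circ\xi,h)=v\circ\xi+O(h^2).\tag{2}$$

### 3.2. Homoclinic orbits

**Lemma 3.1.** *There are transverse homoclinic orbits $\Gamma_0,\dots,\Gamma_7$ of $\gamma$ and small closed balls $O_0,\dots,O_7\subset(-\rho,\rho)^d$ with the following property. The part of $\gamma\cup\Gamma_0\cup\dots\cup\Gamma_7$ in $\xi^{-1}(O_j)$ is a single arc of $\Gamma_j$, and $\xi$ embeds it as a nearly straight curve through the centre of $O_j$.*

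*Proof.* By the Birkhoff–Smale theorem, for each large $n$ there is a transverse homoclinic orbit that follows the given one three times, with $n$ and then $2n$ turns near $\gamma$ in between. Take eight distinct such orbits. Their union with $\gamma$ is compact, and each accumulates only on $\gamma$. In (S) and (R) this suffices, since $\xi$ is an embedding.

In (V), none of these orbits is the time reversal of itself or of another, because reversal puts the longer stay first. Two trajectories of equal energy whose $q$-projections are tangent at a point with $p\ne0$ coincide up to reversal. Hence all crossings and self-crossings with $p\neq0$ are non-tangential.

Choose a compact arc of $\Gamma_j$ with $p\ne0$ whose projection avoids $\xi(\gamma)$. It has only finitely many crossings. Centre $O_j$ at any other interior point of its projection. ∎

### 3.3. Scattering maps

Let $K$ be close to $H_*$ on the complex neighbourhood. The orbits $\gamma$ and $\Gamma_j$ continue to every level $K=E\in J$.

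Let $W(x,\tau)$ be a small function with period $\bar h\le1$ in the time $\tau$. Assume that it vanishes when $K(x)$ is outside a fixed compact subinterval of $\operatorname{int}J$. We consider the flow of $K+W$ on $M\times\mathbb R/\bar h\mathbb Z$.

Take a small hypersurface $\Pi$ across $\gamma$. Let $R$ be the return map of $\Pi\times\mathbb R/\bar h\mathbb Z$ along $\gamma$. Let $Q_j$ be the transition map along $\Gamma_j$, from the local unstable manifold to the local stable manifold. We take $\Pi$ so small that the orbit segments defining $R$ avoid all $\xi^{-1}(O_j)$.

For $W=0$, the periodic orbits form an invariant annulus $\Lambda=\mathbb R/\bar h\mathbb Z\times J$. On it $R$ is the shear
$$f(\tau,E)=(\tau+T(E),E),$$
where $T$ is the period. Thus $\Lambda$ is normally hyperbolic of every order.

The *scattering map* $S_j$ sends $x\in\Lambda$ to $x'\in\Lambda$ if $Q_j$ carries a point on the strong unstable leaf of $x$ to the strong stable leaf of $x'$. For $W=0$,
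$$S_j(\tau,E)=(\tau+t_j(K,E),E).$$
The *delay* $t_j$ is the flight time of $Q_j$, plus terms determined by the flow near $\gamma$.

We use the following standard facts [4, 7, 14]. For every $r$ there is an $r'$ such that they hold when $\|W\|_{r'}$ is small.

**(N1)** The annulus $\Lambda$ persists as a $C^r$ graph over $(\tau,E)$. Near it there are $C^r$ coordinates $(x,u,s)$ that straighten the strong leaves. In these coordinates
$$R(x,u,s)=\big(f(x)+R_c[u,s],\;R_uu,\;R_ss\big).$$
Here $R_c$ is bilinear, $R_u$ is expanding, $R_s$ is contracting, and all three depend on $(x,u,s)$.

**(N2)** The maps $f$ and $S_j$ are $C^r$ diffeomorphisms of $\Lambda$, unperturbed near its boundary. They preserve the area form induced by the Poincaré–Cartan form.

**(N3)** If $W$ is jointly $C^{r'}$ in $(x,\tau)$ and finitely many parameters, then all these objects are jointly $C^r$, with uniform bounds.

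The bounds do not depend on $\bar h$. To see this, lift $\tau$ to $\mathbb R/n\bar h\mathbb Z$ with $1\le n\bar h\le2$.

Given $\lambda<1$ and a large integer $m$, call a closed disc *admissible with base point* $x$ if it is a graph over the $u$-ball that is $\lambda^m$-close in $C^1$ to the local strong unstable leaf of $x$.

**Lemma 3.2.** *There is a $\lambda<1$ such that the following holds for all large $m$. If $\mathcal D$ is admissible with base point $x$, then $R^mQ_j(\mathcal D)$ contains an admissible disc with base point $f^m(x')$, where $x'=S_j(x)+O(\lambda^m)$.*

*Proof.* Let $\lambda_0<1$ bound the normal contraction rates of $R$ and $R^{-1}$. Rescale $E$ so that $\operatorname{Lip}f\le\lambda_0^{-1/4}$.

The disc $Q_j(\mathcal D)$ crosses $\{u=0\}$ transversally, at a point with first coordinate $x'=S_j(x)+O(\lambda^m)$. By the cone condition, its iterates contain graphs of bounded slope. After boundedly many steps these graphs cover the $u$-ball.

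Follow an orbit ending on the $m$-th graph, together with a tangent vector normalised by $|\delta u_m|=1$. At step $i$ we have $s_i=O(\lambda_0^i)$, while $u_i$ and the tangent vector are $O(\lambda_0^{m-i})$.

The formula in (N1) gives $|\delta s_{i+1}|\le\lambda_0|\delta s_i|+C\lambda_0^m$, so $\delta s_i=O(\lambda_0^m)$. It then gives $|\delta x_{i+1}|\le\lambda_0^{-1/4}|\delta x_i|+C\lambda_0^m$, and the same inequality for $|x_i-f^i(x')|$. Both quantities start at $O(\lambda_0^m)$, so they end at $O(\lambda_0^{3m/4})$. Take $\lambda=\lambda_0^{1/2}$. ∎

### 3.4. Slices of a box

**Lemma 3.3.** *Let $B\subset\mathbb R^n$ be a box with sides at least $\ell$, and let $v_1,\dots,v_q\in\mathbb R^n$ have entries bounded by $V$. Let $Z\subset B$ be measurable. If every slice $\{\mu\in\mathbb R^q: g+\sum\mu_iv_i\in Z\}$ has measure at most $\delta$, then*
$$|Z|/|B|\le e\,(nqV/\ell)^q\,\delta .$$

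*Proof.* Put $a=\ell/(nqV)$. Integrate $1_Z(g+\sum\mu_iv_i)$ over $g\in\mathbb R^n$ and $\mu\in[0,a]^q$. The result is $a^q|Z|$. Only those $g$ in a box of volume at most $(1+1/n)^n|B|$ contribute, and each contributes at most $\delta$. ∎

## 4. Proofs

Theorem 2.1 is obtained in four steps.

1. In §4.1 we show that the delays are almost surely non-resonant for all small step sizes.
2. In §4.2 we reduce the integrator to eight maps of an annulus.
3. In §4.3 we show that these maps almost surely have no common curve that is invariant up to an error $e^{-C/h}$.
4. In §4.4 we show that the absence of such curves forces drift.

Throughout, $h\in[\frac1{\nu+1},\frac1\nu]$ and $\nu$ is large.

### 4.1. Non-resonance

Call $(g,h)$ *non-resonant* if the delays of $K_\nu(H_g,h)$ satisfy
$$\max_{2\le j\le7}\operatorname{dist}\Big(\frac{k(t_j-t_1)}h,\mathbb Z\Big)\ge\frac1{k\nu}\qquad\text{for all }k\ge1,\ E\in J.\tag{3}$$

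**Proposition 4.1.** *For almost every $g\in\mathcal B$, the pair $(g,h)$ is non-resonant for all small $h$.*

*Proof.* We first find, for $1\le j\le7$, a function $v_j$ supported in $O_j$ that changes $t_j$ to first order at $(H_*,E_*)$ and leaves the other delays unchanged.

In (S) and (R), take $v_j=(H_*-E_*)\chi$ with a bump function $\chi\ge0$. This only rescales time on the energy level.

In (V), take $v_j$ to be a non-negative bump along the curve $\xi(\Gamma_j)$, with normal gradient equal to $2v_j$ times the curvature vector. The same curve is then a trajectory of $V+\mu v_j$ at energy $E_*$. Its flight time $\int(2(E_*-V-\mu v_j))^{-1/2}ds$ has non-zero derivative in $\mu$.

Normalise the $v_j$, approximate them by polynomials, and shrink $\mathcal B$ and $J$. By (2), on every slice of $\mathcal B$ in these seven directions, the Jacobian matrix of $\mu\mapsto(t_1,\dots,t_7)$ is within $\frac12$ of the identity. The slices are convex, so this map is uniformly bi-Lipschitz.

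Fix $k,E,h$ and put $\delta=1/(k\nu)$. By Lemma 3.3 and Fubini's theorem, the maximum in (3) is at most $2\delta$ with probability $O(\delta^6)$. By (2), a net of $O(k^2\nu\delta^{-2})$ pairs $(E,h)$ determines this maximum everywhere to within $\delta$.

Hence, for given $k$ and $\nu$, condition (3) fails for some $(E,h)$ with probability $O(k^{-2}\nu^{-3})$. Sum over $k$ and apply the Borel–Cantelli lemma. ∎

### 4.2. Reduction to an annulus

**Cells.** Let $A\ge1$ be the constant in Lemma 4.2 below. For $|\alpha|_\infty\le A\nu$, cut the range of $g_\alpha$ into closed intervals of length between $\frac12e^{-\nu}$ and $e^{-\nu}$. Leave the other coefficients free. This divides $\mathcal B$ into finitely many *boxes*.

Hamiltonians in the same box differ by $O(e^{-c\nu})$ on the complex neighbourhood. Choose $c>0$ small enough for this and for (1), and put
$$\varepsilon=e^{-c\nu},\qquad\eta=\varepsilon^L,\qquad r_0=200L.$$
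The integer $L\ge2$ is chosen in Proposition 4.4.

Cut $[\frac1{\nu+1},\frac1\nu]$ into at most $1/\eta$ closed intervals of length at most $\eta$. A *cell* is the product of a box and one such interval. In each cell that contains a non-resonant pair, select one such pair $(\bar g,\bar h)$, and use
$$K=K_\nu(H_{\bar g},\bar h)$$
for the whole cell. By Proposition 4.1, the other cells can be ignored.

A function is said to be $O^*(\delta)$ if, for each $r$, there is a $C$ such that its $C^r$ norm is at most $\nu^C\delta$ for all large $\nu$, uniformly in the cells.

**Suspension.** For $(g,h)$ in the cell,
$$\Psi=\varphi_K^{-\bar h}\circ\Phi_h(H_g)=\mathrm{id}+O(\varepsilon).$$
By (P1), $\Psi$ has a generating function $F=O^*(\varepsilon)$ in a fixed Weinstein chart, with $\Psi=\mathrm{id}+X_F$ to first order. We normalise $F$ to vanish at a fixed point of $\gamma$.

Let $\Psi_s$ be the map generated by $sF$. Let $\zeta\colon[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. The isotopy $\varphi_K^\tau\circ\Psi_{\zeta(\tau/\bar h)}$, for $0\le\tau\le\bar h$, has Hamiltonian $K+W$, where
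$$W=\bar h^{-1}\zeta'(\tau/\bar h)\,F\circ\varphi_K^{-\tau}+\text{terms of higher order in }F.\tag{4}$$

Extend $W$ periodically. Solutions of $K+W$, sampled at the times $n\bar h$, are then numerical trajectories. Finally, multiply $W$ by a fixed cut-off function of $K$ that equals $1$ near $J_1$ and is supported in $\operatorname{int}J$. Since $W=O^*(\varepsilon)$, §3.3 applies.

**The annulus maps.** Put $m=\nu^2$, $\theta=\tau/\bar h\in\mathbb R/\mathbb Z$, and $G_j=f^m\circ S_j$. The derivatives of $f^m$ are polynomial in $\nu$, because $f$ is exponentially close to a shear. Hence
$$G_j(\theta,E)=\big(\theta+a_j(E)+O^*(\varepsilon),\;E+e_j(\theta,E)\big),\qquad e_j=O^*(\varepsilon),\tag{5}$$
where $a_j=(mT+t_j)/\bar h$. Up to a constant factor, the invariant area form is $(1+O^*(\varepsilon))\,d\theta\wedge dE$.

Let $\lambda_k=\frac18\sum_{j=0}^7e^{2\pi ika_j}$. For $k\ne0$, condition (3) gives
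$$\max_{1\le j\le7}|e^{2\pi ika_j}-1|\ge\frac1{|k|\nu},\qquad|\lambda_k|\le1-\frac{c'}{(k\nu)^2}.\tag{6}$$

We also need the dependence of $G_j$ on $F$. Let $\mathcal L_j$ be the derivative of $F\mapsto G_j$ at $F=0$. Apply (N3) to two-parameter families. For each $r$ and all $F,F'=O^*(\varepsilon)$ this gives
$$\|\mathcal L_jF\|_r\le\nu^C\|F\|_{r'},\qquad\|G_j'-G_j-\mathcal L_j(F'-F)\|_r\le\nu^C\varepsilon\|F'-F\|_{r'}.\tag{7}$$

Suppose that $F$ is supported in $\xi^{-1}(O_0)$, and that $E\in J_1$. Then $F$ does not affect $f$ or the local leaves, and these leaves lie in levels of $K$. So the $E$-component of $\mathcal L_jF$ is the first-order change of $K$ along the unperturbed homoclinic solution $x(t)$ issuing from the leaf of $(\theta,E)$. By (4), this change is
$$-\sum_{n\in\mathbb Z}\frac d{dt}F(x(t))\Big|_{t=n\bar h}.\tag{8}$$

### 4.3. Barriers are improbable

A *barrier at height* $E$ is the graph of a function $y\colon\mathbb R/\mathbb Z\to J$ with the following properties:

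- $y$ has mean $E$, and $\|y-E\|_{r_0}\le\varepsilon^{1/2}$;
- for every $j$, the image of the graph under $G_j$ lies within vertical distance $\eta$ of the graph.

We destroy barriers with perturbations that oscillate in step with the integrator. Put $\hat b(k)=\sum_ib_ie^{2\pi ikc_i}$. By Dirichlet's approximation theorem, $\hat b(k)$ is close to $1$ for infinitely many $k$. Fix two such integers $0<k_1<k_2$.

**Lemma 4.2.** *There are constants $A$ and $C$, independent of $L$, with the following property. For each cell and each $\bar E\in J_1$ there are complex polynomials $v_1,v_2$ in $\xi/\rho$, of degree at most $A\nu$ in each variable and with coefficients at most $e^{C\nu}$, for which the following holds.*

*Let $(g,h)$ and $(g',h')$ lie in the cell, and suppose that*
$$H_{g'}-H_g=\operatorname{Re}(z_1v_1+z_2v_2),\qquad z\in\mathbb C^2,\quad|z|\ge\eta^{3/4}.$$
*Then $G_j'-G_j=O^*(|z|)$. At $E=\bar E$ we have*
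$$e_j'-e_j=O(\nu^{-2}|z|)\quad(1\le j\le7),\qquad e_0'-e_0=\nu\operatorname{Re}\sum_{l=1,2}B_lz_le^{-2\pi ik_l\theta}+O(|z|),$$
*where the constants $|B_l|$ are bounded away from zero.*

*Proof.* Let $\Gamma(t)$ be the continuation of $\Gamma_0$ as a solution of $K$ at energy $\bar E$, with $t=0$ near the centre of $O_0$. Choose $\vartheta$ on $O_0$ with $\vartheta(\xi(\Gamma(t)))=t$. Its derivatives can be bounded independently of $K$ and $\bar E$. Let $\chi\ge0$ be a fixed bump function supported inside $O_0$ and positive at its centre. Put
$$w_l=\chi\,e^{2\pi ik_l\vartheta/\bar h}.$$

Substitute $\xi_i=\rho\cos\psi_i$ and expand $w_l$ in a Fourier series in $\psi$. If $A$ is large, the phase has no stationary point for modes with $|n|_\infty>A\nu$. The coefficients of these modes are therefore $O(|n|^{-q})$ for every $q$.

Dropping them leaves a sum $v_l$ of products of Chebyshev polynomials, with
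$$\|v_l-w_l\|_r=O(\nu^{-q})\qquad\text{for all }r,q.\tag{9}$$
The coefficients of the $n$-th Chebyshev polynomial are at most $3^n$. This gives the bound on the coefficients of $v_l$.

Changing $h$ to $h'$ changes $F$ by $O^*(\eta)$. To change $g$ to $g'$, integrate (P2) along the segment between them. Along it $\Psi=\mathrm{id}+O(\varepsilon)$, and the stage maps are within $O(\varepsilon)$ of those at $(\bar g,\bar h)$. Using the latter stage maps and (9), we get
$$F'-F=\operatorname{Re}(z_1U_1+z_2U_2)+O(\nu^{-q}|z|),\qquad U_l=\bar h\sum_ib_i\,w_l\circ\Xi_i ,$$
in every $C^r$ norm and for every $q$. No constant appears, because $U_l$ vanishes on $\gamma$.

By (7), this proves the bound on $G_j'-G_j$. It also reduces the other two claims to evaluating (8) for $U_l$. For $j\ge1$ that sum vanishes, by Lemma 3.1.

For $j=0$, property (P2) gives $\vartheta(\Xi_i(\Gamma(t)))=t+c_i\bar h+O(\bar h^2)$ in $C^1$. Therefore
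$$\frac d{dt}U_l(\Gamma(t))=2\pi ik_l\,\hat b(k_l)\,\chi(\xi(\Gamma(t)))\,e^{2\pi ik_lt/\bar h}+O(\bar h).$$

The solution in (8) is $x(t)=\Gamma(t-\bar h\theta-t_0)$, where $t_0$ does not depend on $\theta$. At the times $n\bar h$, the exponential factor is independent of $n$. The remaining sum is a Riemann sum with $O(\nu)$ terms. Hence (8) equals $\nu B_le^{-2\pi ik_l\theta}+O(1)$, where
$$|B_l|=2\pi k_l\,|\hat b(k_l)|\int\chi(\xi(\Gamma(t)))\,dt .\qquad∎$$

**Lemma 4.3.** *Let $(g,h)$ and $(g',h')$ lie in one cell, with $H_{g'}-H_g=\operatorname{Re}(z_1v_1+z_2v_2)$. If both have a barrier at a height within $\eta$ of $\bar E$, then $|z|<\eta^{3/4}$.*

*Proof.* Suppose that $|z|\ge\eta^{3/4}$. Let $y$ and $y'$ be the barriers. Put $\Delta=y'-y$, $Z=\|\Delta\|_1+|z|$, and $a_j=a_j(\bar E)$.

Let $\theta_j$ be the angle of $G_j(\theta,y(\theta))$. The barrier condition reads
$$y(\theta_j)-y(\theta)=e_j(\theta,y(\theta))+O(\eta),$$
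and likewise with primes.

By (5) and Lemma 4.2, we have $|\theta_j'-\theta_j|\le\nu^CZ$ and $|\theta_j'-\theta-a_j|\le\nu^C\varepsilon^{1/2}$. Moreover, $y$ and $y'$ are within $2\varepsilon^{1/2}$ of $\bar E$ in $C^1$. Subtracting the two barrier conditions therefore gives
$$\Delta(\theta+a_j)-\Delta(\theta)=(e_j'-e_j)(\theta,\bar E)+O(\varepsilon^{1/3}Z).\tag{10}$$

By (6), the Fourier coefficients with $k\ne0$ satisfy
$$|\hat\Delta_k|\le C|k|\nu\,(\nu^C|z|+\varepsilon^{1/3}Z).$$
We use this for $0<|k|\le\varepsilon^{-1/20}$. For larger $k$ we use $|\hat\Delta_k|\le|k|^{-r_0}$, and for $k=0$ we use $|\hat\Delta_0|\le2\eta$. Summation gives
$$\|\Delta\|_1\le C\nu\varepsilon^{-3/20}(\nu^C|z|+\varepsilon^{1/3}Z)+C\eta .$$
Hence $Z\le\varepsilon^{-1/6}|z|$, and the error term in (10) is $O(\varepsilon^{1/6}|z|)$.

Now take $k=\pm k_l$. For $j\ge1$ the right-hand side of (10) is $O(\nu^{-2}|z|)$, so (6) gives $\hat\Delta_k=O(|z|/\nu)$. Equation (10) with $j=0$ then gives $\nu|z_l|=O(|z|)$ for $l=1,2$. This is impossible for large $\nu$. ∎

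**Proposition 4.4.** *Let $L$ be large enough. For almost every $g\in\mathcal B$ and all small $h$, there is no barrier at any height in $J_1$.*

*Proof.* Fix a cell and $\bar E\in J_1$. Consider those $g$ in its box for which some $h$ in its interval gives a barrier at a height within $\eta$ of $\bar E$. This set is compact, by the Arzelà–Ascoli theorem.

By Lemma 4.3, its slices in the four real directions given by $v_1,v_2$ have diameter at most $\eta^{3/4}$. So they have measure $O(\eta^3)$. Lemma 3.3 and Fubini's theorem bound the relative measure of the set in its box by $e^{C_1\nu}\eta^3$, where $C_1$ is independent of $L$.

Sum over the boxes, over the at most $1/\eta$ intervals of step sizes, and over $O(1/\eta)$ heights $\bar E$. The probability of a barrier for the given $\nu$ is then $O(e^{C_1\nu}\eta)$. Choose $L$ with $cL\ge C_1+1$, and apply the Borel–Cantelli lemma. ∎

### 4.4. Drift in the absence of barriers

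Fix $(g,h)$ with no barrier at heights in $J_1$. We first replace $E$ by a function whose increment, averaged over $j$, is almost independent of $\theta$.

**Lemma 4.5.** *There is a function $Y=E+O^*(\varepsilon)$ near $\mathbb R/\mathbb Z\times J_1$ such that, in the coordinates $(\theta,Y)$,*
$$G_j(\theta,Y)=\big(\theta+a_j(Y)+O^*(\varepsilon),\;Y+D_j(\theta,Y)\big),\qquad D_j=O^*(\varepsilon),$$
*and $\frac18\sum_jD_j=\beta(Y)+O^*(\varepsilon^{L+2})$ for some function $\beta$.*

*Proof.* Start from $Y=E$. Suppose that $\frac18\sum_jD_j=\beta(Y)+P(\theta,Y)$, where $\beta=O^*(\varepsilon)$ and where $P=O^*(\varepsilon^i)$ has zero mean in $\theta$. By (6),
$$\psi=\sum_{k\ne0}\frac{\hat P_k(Y)}{1-\lambda_k(Y)}\,e^{2\pi ik\theta}=O^*(\varepsilon^i).$$

Replace $Y$ by $Y+\psi$. This adds $\psi\circ G_j-\psi$ to $D_j$, and the average of these terms over $j$ is $-P+O^*(\varepsilon^{i+1})$. Expressing $\beta$ in the new coordinate costs another $O^*(\varepsilon^{i+1})$. Absorb the mean of the new remainder into $\beta$, and repeat until $i=L+2$. ∎

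By Lemma 3.2, each admissible disc has eight admissible *successors*. If its base point is $x$, then the $j$-th successor has base point $G_j(x)+O(\nu^C\lambda^{\nu^2})$. This error is smaller than any fixed power of $\varepsilon$.

**Proposition 4.6.** *Let $n=\lceil\varepsilon^{-1/10}\rceil$. Start from an admissible disc whose base point lies over a fixed compact subinterval of $\operatorname{int}J_1$. Then some chain of $n+1$ successors increases $Y$ by at least $\eta^2$, and another decreases it by at least $\eta^2$.*

*Proof.* We prove the increase; the decrease is symmetric. Let $Y_0$ be the initial value of $Y$, and put
$$d_j(\theta)=D_j(\theta,Y_0),\qquad\kappa=\max_{j,\theta}|d_j(\theta)|.$$
The curve $Y=Y_0$ is a graph that is $O^*(\varepsilon)$-close to a constant. It is not a barrier, so $\kappa>\eta/2$.

*The mean increment is negligible.* The map $G_j$ preserves area and the boundary circles of $\Lambda$. So the signed area between the curve $Y=Y_0$ and its image is zero. This gives $|\int d_j\,d\theta|\le\nu^C\varepsilon\kappa$. Together with Lemma 4.5, it yields
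$$\Big|\tfrac18\sum_jd_j(\theta)\Big|\le\varepsilon^{3/4}\kappa\qquad\text{for all }\theta.\tag{11}$$

*The best increment is large on an arc.* Let $d^+=\max_jd_j$. By (11), we have $d^+\ge-\varepsilon^{3/4}\kappa$ everywhere and $d^+\ge\kappa/8$ somewhere. Interpolation between $C^0$ and $C^{r_0}$ gives
$$\|d_j\|_1\le C\kappa^{1-1/r_0}\le\varepsilon^{-1/100}\kappa .$$
Hence $d^+\ge\kappa/16$ on an arc of length $\ell=\varepsilon^{1/100}/8$.

*A random chain reaches the arc.* Choose the first $n$ successors independently and uniformly. At the last step, choose a $j$ that maximises $d_j$ at the current angle.

Since $|\partial_YD_j|\le\nu^C\varepsilon$, induction shows that $|Y-Y_0|\le2(n+1)\kappa$ along the chain. It also shows that each increment of $Y$ equals $d_j(\theta)$ up to an error $\varepsilon^{3/4}\kappa$.

After $n$ steps, the angle is within $\varepsilon^{1/2}$ of the random walk with steps $a_j(Y_0)$. The Fourier coefficients of the law of this walk have modulus $|\lambda_k|^n$. By (6), they are at most $\exp(-c'\varepsilon^{-1/30}\nu^{-2})$ for $0<|k|\le\varepsilon^{-1/30}$.

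By the Erdős–Turán inequality, this law has discrepancy $O(\varepsilon^{1/30})$, which is much smaller than $\ell$. So the angle lies in the arc with probability at least $\ell/2$.

By (11), the expected total increment of $Y$ is therefore at least
$$\kappa\Big(\frac\ell{32}-2(n+1)\varepsilon^{3/4}\Big)\ge\frac{\kappa\ell}{64}\ge\eta^2 .$$
Some chain does at least as well as the expectation. ∎

*Proof of Theorem 2.1.* Let $g$ satisfy Propositions 4.1 and 4.4, and let $h$ be small. Start from a local strong unstable leaf at height $E_0$. Apply Proposition 4.6 repeatedly, first towards $E_1$, then towards $E_2$, and so on.

Each chain changes $Y$ by less than $\varepsilon^{1/2}$. Thus each target is reached to within $\varepsilon^{1/2}$, after $O(\eta^{-2})$ chains. Each chain takes $O(nm\nu)$ steps of the integrator. The number of steps between consecutive targets is therefore at most $e^{C/h}$.

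The preimages of the successive discs form a nested sequence of non-empty compact sets. A common point gives one solution of $K+W$ that passes through all the discs.

Along this solution, $K$ is within $O^*(\varepsilon)$ of the value of $Y$ at the current base point. So the solution stays where the cut-off equals $1$, and its samples at multiples of $\bar h$ form a numerical trajectory. Since $H=K+O(h^2)$, this trajectory has the required energies. ∎

## 5. Outlook

**Individual Hamiltonians.** The theorem concerns almost every Hamiltonian, and does not decide the question for a given one, such as Hénon–Heiles. Some exceptions are unavoidable, since a method may conserve a special Hamiltonian exactly.

**Many degrees of freedom.** For $N\ge3$ the horseshoe is a hypothesis. We have not proved that almost every Hamiltonian on $(S^2)^N$ has one.

**Statistics of the drift.** Every finite stage of an itinerary is followed by an open set of initial data, but the proof gives no useful lower bound on its volume. The constants $c$ and $C$ in Corollary 2.2 are also not matched.

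## Appendix A. The variation formula

Consider a symplectic Runge–Kutta step $z_0\mapsto z_1$ for $H+\mu v$ on a vector space, with stages $Z_i$ and slopes $k_i=X_{H+\mu v}(Z_i)$. Let $\delta$ and $d$ denote differentiation with respect to $\mu$ and $z_0$. The relations $b_ia_{ij}+b_ja_{ji}=b_ib_j$ give
$$\omega(\delta z_1,dz_1)=h\sum_ib_i\big(\omega(\delta k_i,dZ_i)+\omega(\delta Z_i,dk_i)\big).$$

The terms containing the Hessian cancel. With the convention $\omega(X_v,\cdot)=dv$, what remains is $d\big(h\sum_ib_iv(Z_i)\big)$. This is (P2), with $\Xi_i=Z_i$ and $c_i=\sum_ja_{ij}$.

Taking $v=H$ shows that $h\mapsto\Phi_h$ is a Hamiltonian isotopy. Summing the relations gives $\sum b_ic_i=\frac12$, so the order is at least two. Analyticity follows from the implicit function theorem.

In (S), the step is equivariant under $\mathrm U(1)^N$ and preserves its quadratic momenta, as in [18]. The Hopf projections $\Xi_i$ of the stages are invariant under this group. Hence the step and the variation formula descend to $(S^2)^N$.

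In (V), differentiating the two half kicks gives $U=\frac h2(v(q_0)+v(q_1))$. Thus $b=(\frac12,\frac12)$ and $c=(0,1)$. Property (P1) holds because the method is a symmetric composition of Hamiltonian flows.

## Appendix B. Horseshoes on $S^2\times S^2$

We use Sard's theorem in the following form. Suppose that a family of smooth maps between finite-dimensional manifolds depends on $g$, and that its derivatives in the $g_\alpha$ span the target. Then almost every member is transverse to any given countable family of submanifolds. Indeed, finitely many coefficients suffice locally, so parametric transversality and Fubini's theorem apply.

We apply this to three families:

- the 2-jet of $H_g$;
- the displacement and 3-jet of the return map near a closed orbit, traversed once, on a rational energy level;
- the difference between points of a stable and an unstable manifold in a section of such a level.

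The spanning condition is clear for the first family. For the other two it follows from the local perturbation lemma [21, 23]: a Hamiltonian perturbation of a Poincaré map with small support is induced by a smooth perturbation of $H$. These smooth perturbations can be approximated by polynomials.

Hence almost every $H_g$ has the following properties.

1. Its minimum is non-degenerate, with frequencies $\omega_1>\omega_2$ and $\omega_1\ne2\omega_2$.
2. On rational levels, no closed orbit has a root of unity as a non-trivial multiplier, and every elliptic closed orbit has non-zero twist.
3. On rational levels, stable and unstable manifolds of hyperbolic closed orbits meet transversally.

By the first property and Lyapunov's centre theorem, a rational level near the minimum contains an elliptic closed orbit. By the second property and Moser's twist theorem, its return map has an invariant annulus on which it is a monotone twist map.

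Choose a rational rotation number inside the twist interval. The minimising periodic orbits are non-degenerate, hence finite in number and hyperbolic [17]. Neighbouring ones are joined by heteroclinic orbits in both directions [1]. These are transverse by the third property, and the inclination lemma then gives a transverse homoclinic orbit. This completes the proof of Corollary 2.2. ∎
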